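\documentclass[12pt]{amsart}
\usepackage{amssymb,enumerate}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{convention}[theorem]{Convention}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\J}{\mathcal{J}}
\newcommand{\Hn}{\mathcal{H}^n}
\newcommand{\sd}{\mathbin{\triangle}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dive}{div}

\title{Flows with surgery beyond two-convexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a mean curvature flow with surgery starting at an arbitrary closed embedded hypersurface in $\R^{n+1}$ for $n\leq 6$, with no convexity or genericity assumption. All time slices are smooth, and all surgeries take place at one prescribed scale. Each surgery is confined to the thin part, lowers the curvature bound, and decreases area in a local sense. For every $n\geq 7$ we show that such flows need not exist. For mean-convex hypersurfaces we construct them in all dimensions. In that case the surgeries preserve $k$-convexity and noncollapsing, remove only handles of index less than $k$, and approximate the level set flow at the optimal rate.
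\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A flow with surgery replaces a singular evolution by finitely many smooth ones, all of which obey one curvature bound. This paper determines in which dimensions the mean curvature flow of every closed embedded hypersurface admits such a replacement.\\

For two-convex hypersurfaces in $\R^{n+1}$, flows with surgery are due to Huisken-Sinestrari \cite{HS} if $n\geq 3$, and to Brendle-Huisken \cite{BH} and Haslhofer-Kleiner \cite{HK_surgery} if $n=2$. Haslhofer \cite{Has} reproved the latter theorem, on mean-convex surfaces in $\R^3$, using the regularity theory of the level set flow in place of smooth a priori estimates. Daniels-Holgate \cite{DH} treated flows with only spherical and neck singularities. By \cite{BK,CCS} this covers generic surfaces in $\R^3$.

Three recent papers go beyond two-convexity in higher dimensions. Sz\'ekelyhidi \cite{Sz} showed that a mean-convex flow can be adjusted by finitely many small isotopies so that it has only spherical and nondegenerate cylindrical singularities. The topology then changes at the singularities, as described by Sun-Wang-Xue \cite{SWX}. Daniels-Holgate, Hershkovits and Sz\'ekelyhidi \cite{DHS} proved that generic surfaces in $\R^3$ and generic mean-convex hypersurfaces develop only finitely many singularities. Bamler-Schulze-Wang \cite{BSW} replaced the space-time track of a flow with cylindrical singularities by a smooth hypersurface on which time is a Morse function. The flows in \cite{Sz,DHS} have unbounded curvature, and the resolution in \cite{BSW} does not solve the equation near the singular set. All these results concern flows whose singularities are spherical or cylindrical.\\

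Our first theorem assumes nothing about curvature or singularities. Let $\rho(K)$ be the largest number such that the smooth compact domain $K$ has interior and exterior tangent balls of that radius at every boundary point. A \emph{$(\Gamma,r)$-flow} moves by smooth mean curvature flow until $\rho$ drops to $r$, and is then modified so that $\rho\geq 2r$. The modification takes place within distance $\Gamma r$ of the points that have no pair of tangent balls of radius larger than $\Gamma r$. It decreases the area with respect to every weight that varies slowly at scale $\Gamma r$. After finitely many steps nothing is left. See Definitions \ref{def_surgery} and \ref{def_flow} for details.

\begin{theorem}[existence for arbitrary hypersurfaces]\label{thm_general}
Let $2\leq n\leq 6$. There is a constant $\Gamma=\Gamma(n)$ such that for every smooth compact domain $K_0\subset\R^{n+1}$ and every $r\leq\frac12\rho(K_0)$ there exists a $(\Gamma,r)$-flow starting at $K_0$. It has at most $C(n)r^{-n}\Hn(\partial K_0)$ surgery times.
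\end{theorem}

As $r\to0$ these flows subconverge to an integral Brakke flow, and the enclosed regions subconverge to a family of sets that is continuous in $L^1$ (Theorem \ref{thm_convergence}). The range of dimensions is sharp:

\begin{theorem}[nonexistence]\label{thm_non}
For every $n\geq7$ there is a smooth compact domain $K_0\subset\R^{n+1}$ with the following property. For each $\Gamma<\infty$ and all sufficiently small $r>0$, no $(\Gamma,r)$-flow starts at $K_0$.
\end{theorem}

For mean-convex domains there is no restriction on the dimension, and we obtain much more information. Recall that $K$ is \emph{$k$-convex} if the sum of the $k$ smallest principal curvatures of $\partial K$ is positive, so that $n$-convex means mean-convex.

\begin{theorem}[existence for mean-convex hypersurfaces]\label{thm_convex}
For every $n\geq2$ there are constants $\Gamma$ and $C$ with the following property. Let $K_0\subset\R^{n+1}$ be a smooth compact $k$-convex domain, $1\leq k\leq n$, with level set flow $\{L_t\}$. Then for every $r\leq r_0(K_0)$ there exists a $(\Gamma,r)$-flow $\{K_t\}$ starting at $K_0$ such that:
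\begin{enumerate}[(a)]
\item The domains $K_t$ are nested and $k$-convex.
\item They have interior and exterior tangent balls of radius $\alpha/H$ at each boundary point, where $\alpha=\alpha(K_0)>0$.
\item At each surgery time, the domain before surgery is diffeomorphic to the domain after surgery with finitely many handles of index at most $k-1$ attached.
\item $L_{t+Cr^2}\subseteq K_t\subseteq L_t$ for all $t\geq0$.
\end{enumerate}
\end{theorem}

For $k=2$, item (c) says that the topological effect of a surgery is to cut necks and discard balls, as in the classical constructions. The time shift in (d) improves the shift of order $r$ in \cite[Proposition 3.1]{Has}, which quantifies results of Head \cite{Head} and Lauer \cite{Lauer}. A round ball shows that the order $r^2$ is optimal. The handle decomposition of $K_0$ that results from (c) is known, see e.g.\ \cite{BSW}. What is new is that it is realized by smooth mean curvature flows with uniform estimates at a single scale.

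Let us point out two limitations. First, our surgeries are specified by their properties. They are not replacements of $\delta$-necks by standard caps, which cannot suffice once the singularities are not necks. Theorem \ref{thm_non} refers to the same notion. Second, Theorem \ref{thm_general} does not restrict the type of the topological change. In particular, for surfaces in $\R^3$ that are not mean-convex we do not prove that the genus is nonincreasing.\\

We now describe the proofs. The usual difficulty is that estimates may deteriorate as surgeries accumulate. Both of our constructions avoid it by using a surgery whose quality does not depend on the earlier ones.

For Theorem \ref{thm_general}, given the domain $K$ at a surgery time, we minimize
\begin{equation}\label{eq_intro}
E\mapsto P(E)+\Lambda|E\sd K|,
\end{equation}
where $P$ is the perimeter and $\Lambda$ is a small multiple of $1/r$. For $n\leq6$ the minimizer is regular at scale $1/\Lambda$, whatever $K$ is. We smooth it and glue it to $K$ where the two are very close. The functional \eqref{eq_intro} computes the flat norm and is well known in image processing \cite{CE,Allard,MV}. It is a relative of the one used by Almgren-Taylor-Wang \cite{ATW}. The idea of alternating a flow step with an area-reducing step, tested against slowly varying weights, comes from the construction of weak solutions by Brakke \cite{Brakke} and Kim-Tonegawa \cite{KT}. For Theorem \ref{thm_non} we show that no surgery is possible on a region modeled on an area-minimizing hypersurface. Such regions occur in Liu's compact versions \cite{Liu} of the flows of Vel\'azquez \cite{Vel}.

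For Theorem \ref{thm_convex} we take from \cite{Head,Lauer,Has} the idea of comparing with the level set flow. Before any surgery is done, we construct smooth $k$-convex domains $W_t$ with bounded geometry at scale $r$, which shrink at least as fast as mean curvature flow. They lag behind $L_t$, or run ahead of it, by a time of order at most $r^2$, and by much less where the curvature is small compared to $1/r$. The main ingredient is a Lyapunov function for the linearized arrival time equation (Lemma \ref{lem_lyapunov}). One step, in which we mollify and pass to a Morse function, is a quantitative form of the idea in \cite{BSW}. The flow with surgery stays between $W_t$ and $L_t$, and a surgery resets it to $W_t$ in the region of high curvature.

\bigskip

\section{Definitions and basic properties}

A \emph{domain} is the closure $K\subset\R^{n+1}$ of a bounded open set with smooth boundary. It may be disconnected, and it may be empty unless it is an initial condition. We write $\mu_K=\Hn\lfloor\partial K$, denote the outward unit normal by $\nu$, and denote Lebesgue measure by $|\cdot|$. For $x\in\partial K$, define $\rho_K(x)$ by
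\begin{equation}\label{eq_rho}
\frac1{\rho_K(x)}=\sup_{y\in\partial K\setminus\{x\}}\frac{2|\langle y-x,\nu(x)\rangle|}{|y-x|^2}.
\end{equation}
This is the largest radius for which both open balls tangent to $\partial K$ at $x$ are disjoint from $\partial K$. Set $\rho(K)=\min\rho_K$ and $\rho(\emptyset)=\infty$. The number $\rho(K)$ is continuous under $C^2$ convergence.

\begin{convention}
Unless indicated otherwise, $c>0$ and $C<\infty$ depend only on $n$ and may change from line to line. We write $\zeta_\eps$ for a standard radial mollifier at scale $\eps$.
\end{convention}

If $\rho(K)\geq r$, then the principal curvatures are bounded by $1/r$, and in each ball of radius $cr$ centered on $\partial K$ the boundary is a single graph of small slope. Conversely, such graphical descriptions with curvature at most $C/r$ imply $\rho(K)\geq cr$.

\begin{definition}[surgery]\label{def_surgery}
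A domain $K^+$ is obtained from a domain $K^-$ by a \emph{$(\Gamma,r)$-surgery} if:
\begin{enumerate}[(a)]
\item $\rho(K^+)\geq2r$.
\item $K^+\sd K^-$ lies in the $\Gamma r$-neighborhood of $\{x\in\partial K^-:\rho_{K^-}(x)\leq\Gamma r\}$.
\item For every positive $\phi\in C^1(\R^{n+1})$ with $|\nabla\phi|\leq\phi/(\Gamma r)$ we have
\begin{equation}\label{eq_weighted}
\mu_{K^+}(\phi)+\frac1{\Gamma r}\int_{K^+\sd K^-}\phi\leq\mu_{K^-}(\phi).
\end{equation}
\end{enumerate}
\end{definition}

The weights in (c) prevent a surgery from creating area in one place at the expense of area removed far away. All three conditions persist if $\Gamma$ is increased.

\begin{definition}[flow with surgery]\label{def_flow}
A \emph{$(\Gamma,r)$-flow} consists of smooth mean curvature flows of domains $\{K^i_t\}_{t\in[t_{i-1},t_i]}$, where $0=t_0<\dots<t_N<\infty$, such that for $i=1,\dots,N$:
\begin{enumerate}[(a)]
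\item $\rho(K^i_t)>r$ for $t<t_i$, and $K^-_{t_i}:=K^i_{t_i}$ satisfies $\rho(K^-_{t_i})=r$.
\item $K^+_{t_i}$ is obtained from $K^-_{t_i}$ by a $(\Gamma,r)$-surgery, where $K^+_{t_i}:=K^{i+1}_{t_i}$ for $i<N$ and $K^+_{t_N}:=\emptyset$.
\end{enumerate}
We write $K_t$ for the time slices, with $K_{t_i}=K^-_{t_i}$ and $K_t=\emptyset$ for $t>t_N$.
\end{definition}

\begin{proposition}[basic properties]\label{prop_basic}
Let $\{K_t\}$ be the smooth mean curvature flow of a nonempty domain with $\rho(K_0)\geq2r$. Then there is a first time $T$ with $\rho(K_T)=r$, and:
\begin{enumerate}[(a)]
\item $T\geq2cr^2$, and $|\nabla^jA|\leq C(n,j)r^{-1-j}$ for $t\in[T-cr^2,T]$.
\item Any $(\Gamma,r)$-surgery on $K_T$ decreases the area by at least $c\Gamma^{-1}r^n$.
\end{enumerate}
\end{proposition}

\begin{proof}
Scale so that $r=1$. The time $T$ exists since the curvature blows up in finite time. By the maximum principle, for $t\leq c$ the principal curvatures are bounded by $2/3$ and $|\nabla A|\leq Ct^{-1/2}$. So points move by at most $Ct$ and normals by at most $C\sqrt t$. Consider the quotient in \eqref{eq_rho}. Two points whose initial distance is below a small dimensional constant are intrinsically close, so their quotient is at most $9/10$ by the curvature bound. For all other pairs it is at most $1/2+C\sqrt t$. This bounds $T$ from below, and the interior estimates \cite{EH} give the rest of (a).

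For (b), by \eqref{eq_weighted} with $\phi=1$ it suffices to show that $|K^+\sd K_T|\geq c$. Otherwise there is a sequence of examples in which this volume tends to zero. Translate so that $\rho_{K_T}(0)=1$. Along a subsequence, $K_T$ converges in $C^2_{\mathrm{loc}}$ and $K^+$ converges in $C^1_{\mathrm{loc}}$, and the limits are the same set $K$. The first convergence gives $\rho_K(0)=1$ and the second gives $\rho_K(0)\geq2$, a contradiction.
\end{proof}

\bigskip

\section{Surgery by minimization}

In this section we show that for $n\leq6$ a surgery is always possible. For a set $E$ of finite perimeter, $\mu_E$ denotes its perimeter measure. We refer to \cite{Maggi} for the standard theory of such sets.

Given a domain $K$, let $E$ minimize $P(E)+|E\sd K|$. Intersecting with the convex hull of $K$ does not increase either term, so a bounded minimizer exists.

\begin{lemma}[minimizers]\label{lem_min}
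Let $n\leq6$. After modifying $E$ on a null set, the following holds.
\begin{enumerate}[(a)]
\item In each ball of radius $c$ centered on $\partial E$, the set $E$ is the subgraph of a function of small slope whose $C^{1,\beta}$-norm is at most $C(n,\beta)$ for every $\beta<1$.
\item For every nonnegative $\phi\in C^1_c(\R^{n+1})$ we have
\begin{equation}\label{eq_minweight}
\mu_E(\phi)+\int_{E\sd K}\big(\phi-|\nabla\phi|\big)\leq\mu_K(\phi).
\end{equation}
\item Almost every point of $E\sd K$ is within distance $n+2$ of $\{\rho_K\leq n+2\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We have $P(E)\leq P(F)+|E\sd F|$ for all $F$. Any sequence of such sets, blown up at boundary points by factors tending to infinity, subconverges to an entire perimeter minimizer. Since $n\leq6$, the limit is a halfspace by Simons' theorem. Thus the excess is small at a scale that depends only on $n$. The regularity theorem for almost minimizers \cite[Chapters 21, 26 and 28]{Maggi} gives a graphical description with a uniform $C^{1,1/4}$ bound. The graph has weak mean curvature bounded by $1$, so linear elliptic theory gives uniform interior $C^{1,\beta}$ bounds for all $\beta<1$.

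(b) We may assume that $\phi$ is smooth. Put $D=E\sd K$ and $O_s=\{\phi>s\}$. Comparing $E$ with $(K\cap O_s)\cup(E\setminus O_s)$ gives, for almost every $s>0$,
\begin{equation}\label{eq_slices}
\mu_E(O_s)+|D\cap O_s|\leq\mu_K(O_s)+\Hn(D\cap\partial O_s).
\end{equation}
Now integrate in $s$ and use the coarea formula.

(c) Let $B\subset K$ be an open ball of radius $n+2$, say centered at the origin. The divergence theorem for the field $x/(n+2)$ gives $P(E\cap B)\geq\frac{n+1}{n+2}|E\cap B|$ and $P(B)=\frac{n+1}{n+2}|B|$. By minimality and submodularity of the perimeter,
\[
|B\setminus E|\leq P(E\cup B)-P(E)\leq P(B)-P(E\cap B)\leq\tfrac{n+1}{n+2}|B\setminus E|.
\]
Hence $|B\setminus E|=0$. Passing to complements, $|B\cap E|=0$ if $B\cap K=\emptyset$. Finally, suppose that $z\notin\partial K$ lies in no open ball of radius $n+2$ disjoint from $\partial K$. Then a nearest point $x\in\partial K$ satisfies $|z-x|\leq n+2$ and $\rho_K(x)\leq n+2$.
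\end{proof}

\begin{lemma}[smoothing]\label{lem_smooth}
Fix $\beta\in(0,1)$. For $\eps\leq\eps_0(n,\beta)$ the set $E'=\{\zeta_\eps*1_E\geq\frac12\}$ is a domain with $\rho(E')\geq c\eps^{1-\beta}$. For every unit ball $B$ and every $\phi\in C^1_c(B)$ we have
\begin{equation}
|(E\sd E')\cap B|\leq C\eps,\qquad|\mu_{E'}(\phi)-\mu_E(\phi)|\leq C\eps^\beta\|\phi\|_{C^1}.
\end{equation}
Here the constants also depend on $\beta$.
\end{lemma}

\begin{proof}
The sets $E$ and $E'$ agree outside the $\eps$-neighborhood of $\partial E$. Let $x\in\partial E$, and let $\Pi$ be the tangent halfspace at $x$. By Lemma \ref{lem_min}(a), on $B(x,2\eps)$ we have $|\nabla^j(\zeta_\eps*1_E-\zeta_\eps*1_\Pi)|\leq C\eps^{\beta-j}$ for $j\leq2$. The function $\zeta_\eps*1_\Pi$ depends on one variable and has slope at least $c/\eps$ near its level $\frac12$. Also, where $E$ is the subgraph of $f$, the function $\zeta_\eps*1_E$ is monotone on vertical lines. Hence $E'$ is there the subgraph of a smooth $f'$ with
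\[
|f'-f|\leq C\eps,\qquad|\nabla f'-\nabla f|\leq C\eps^\beta,\qquad|\nabla^2f'|\leq C\eps^{\beta-1}.
\]
This implies the lemma.
\end{proof}

We cannot take $K^+=E'$, since smoothing produces errors also where nothing was gained. We therefore use $E'$ only where it differs from $K$ by a definite volume.

\begin{theorem}[surgery for arbitrary domains]\label{thm_surgery}
Let $n\leq6$ and $C_1<\infty$. There is $\Gamma=\Gamma(n,C_1)$ such that every domain $K$ with $\rho(K)\geq r$ and $|\nabla A|\leq C_1r^{-2}$ admits a $(\Gamma,r)$-surgery.
\end{theorem}

\begin{proof}
In this proof constants may depend on $C_1$. We will choose $\ell\geq10$ large. By scaling, we may then assume that $r$ is a fixed number, as small as we like in terms of $\ell$. The constants $c$ and $C$ are independent of $\ell$ and $r$. Set
\begin{equation}
m=4(n+1),\qquad\eta=r^m,\qquad\eps=r^{2m+2},\qquad\beta=1-\tfrac1{4m+4}.
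\end{equation}
Then the domain $E'$ from Lemma \ref{lem_smooth} (smoothing) satisfies $\rho(E')\geq cr^{1/2}$, and we have $\eps^\beta\leq r\eta$. Put $D'=E'\sd K$.

Consider the balls $B_i=B(z_i,\ell)$, where $z_i$ runs through $\frac\ell{n+1}\mathbb{Z}^{n+1}$, and let
\begin{equation}
I=\{i:|D'\cap2B_i|\geq\eta\}.
\end{equation}
Choose a smooth function $\chi:\R^{n+1}\to[0,1]$ that equals $1$ on $\bigcup_{i\in I}2B_i$, is supported in $\bigcup_{i\in I}3B_i$, and satisfies $|\nabla^j\chi|\leq C\ell^{-j}$ for $j\leq2$. If $\chi(z)<1$ and $z\in B_j$, then $j\notin I$. In particular,
\begin{equation}\label{eq_light}
|D'\cap B(z,\ell)|<\eta\qquad\text{whenever }\chi(z)<1.
\end{equation}

\begin{claim}[closeness]\label{claim_close}
In the $2$-neighborhood of $\{\chi<1\}$, the hypersurface $\partial E'$ is the normal graph over $\partial K$ of a function $f$, the two domains lie on the same side, and
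\begin{equation}\label{eq_f}
|f|\leq Cr^4,\qquad|\nabla f|\leq Cr^{3/2},\qquad|A_{\partial K}|+|\nabla^2f|\leq Cr^{-1/2}.
\end{equation}
\end{claim}

\begin{proof}[Proof of Claim \ref{claim_close}]
Both domains have $\rho\geq r$. If a point $x$ on one boundary has distance at least $d$ from the other, where $d\leq r$, then $D'\cap B(x,d)$ contains a ball of radius $d/2$. So by \eqref{eq_light} the boundaries are within distance $Cr^4$ of each other in the region under consideration. By the ball condition, their tangent planes at nearby points differ by at most $C(r^4/r)^{1/2}$. The domains lie on the same side, again by \eqref{eq_light}. This gives $f$ and the first two estimates.

Next, in a ball of radius $cr$ write both boundaries as graphs over a common plane, and compare their second difference quotients with step $r^{3/2}$. The graph function of $\partial K$ has third derivatives bounded by $Cr^{-2}$, so
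\[
|A_{\partial K}|\leq C\big(\sup|A_{\partial E'}|+r^4r^{-3}+r^{3/2}r^{-2}\big)\leq Cr^{-1/2}.
\]
Finally, $|\nabla^2f|\leq C(|A_{\partial K}|+|A_{\partial E'}|+|f||\nabla A_{\partial K}|)\leq Cr^{-1/2}$.
\end{proof}

Define $K^+$ by starting from $E'$ and replacing the graph of $f$ by the graph of $\chi f$. Then $\partial K^+$ is the image of $\partial E'$ under a map that moves points by at most $Cr^4$ and is $C^1$-close to the inclusion. By \eqref{eq_f} its curvature is at most $Cr^{-1/2}$. Hence
\begin{equation}
\rho(K^+)\geq cr^{1/2}\geq2r.
\end{equation}
Moreover, $K^+=K$ outside $\bigcup_{i\in I}4B_i$. For $i\in I$ we have $|(E\sd K)\cap2B_i|\geq\eta-C\ell^{n+1}\eps>0$. So by Lemma \ref{lem_min}(c), the set $K^+\sd K$ lies within distance $C\ell$ of $\{\rho_K\leq n+2\}$.

It remains to prove \eqref{eq_weighted}. Let $\phi>0$ satisfy $|\nabla\phi|\leq\phi/\ell$. Let $N$ be the $1$-neighborhood of $\{0<\chi<1\}$, and set
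\[
\Sigma=\eta\sum_{i\in I}\phi(z_i),\qquad G=\int_{D'}\chi\phi.
\]
The balls $10B_i$ have bounded overlap, and $\phi$ is comparable to $\phi(z_i)$ on $10B_i$. The set $N$ is covered by the balls $2B_j$ with $j\notin I$ for which $B_j$ meets some $3B_i$ with $i\in I$. Therefore
\begin{equation}\label{eq_gain}
\int_{D'\cap N}\phi\leq C\Sigma\leq CG.
\end{equation}
By \eqref{eq_f}, the area element of the graph of $f$ is
\[
J[f]=\det(1+fA)\sqrt{1+|(1+fA)^{-1}\nabla f|^2}=\sqrt{1+|\nabla f|^2}+Hf+O(r|f|),
\]
and the same expansion holds for $\chi f$. Since $\sqrt{1+|p|^2}$ is convex and $1$-Lipschitz in $p$, we get
\[
J[\chi f]\leq\chi J[f]+(1-\chi)+C\ell^{-1}|f|.
\]
Along the normal segment from $\partial K$ to $\partial E'$, the functions $\phi$ and $\chi\phi$ vary by at most $C\ell^{-1}\phi|f|$. None of these errors occurs on a segment near which $\chi\equiv0$ or $\chi\equiv1$, and all other segments lie in $N$. Integrating and using \eqref{eq_gain}, we obtain
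\begin{equation}\label{eq_interp}
\mu_{K^+}(\phi)\leq\mu_{E'}(\chi\phi)+\mu_K((1-\chi)\phi)+C\ell^{-1}G.
\end{equation}
Now apply \eqref{eq_minweight} to $\chi\phi$. By Lemma \ref{lem_smooth} (smoothing), replacing $E$ by $E'$ there causes an error of at most $C\ell^{n+1}\eps^\beta\sum_{i\in I}\phi(z_i)\leq C\ell^{n+1}r\Sigma$. Also, $\int_{D'}|\nabla(\chi\phi)|\leq C\ell^{-1}G$ by \eqref{eq_gain}. Thus
\begin{equation}\label{eq_compare}
\mu_{E'}(\chi\phi)+G\leq\mu_K(\chi\phi)+C(\ell^{-1}+\ell^{n+1}r)G.
\end{equation}
Add \eqref{eq_interp} and \eqref{eq_compare}, and choose $\ell$ large and then $r$ small. This gives $\mu_{K^+}(\phi)+\frac12G\leq\mu_K(\phi)$. Finally, $K^+\sd K\subseteq D'\cap(\{\chi=1\}\cup N)$, so $\int_{K^+\sd K}\phi\leq CG$ by \eqref{eq_gain}. The theorem follows with $\Gamma=C\ell/r$.
\end{proof}

\bigskip

\section{Barriers for mean-convex flows}

In this section and the next, $n\geq2$ is arbitrary and $K_0$ is a $k$-convex domain. Its level set flow is $L_t=\{u\geq t\}$, where $u:K_0\to[0,\infty)$ is the arrival time. By Colding-Minicozzi \cite{CM}, the function $u$ is $C^{1,1}$ and is smooth away from its critical set $Z$. This set is the singular set of the flow, and it is a compact null set in the interior of $K_0$. Put
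\begin{equation}
q=|\nabla u|^2,\qquad Q[w]=\Delta w-\frac{\nabla^2w(\nabla w,\nabla w)}{|\nabla w|^2}.
\end{equation}
A regular superlevel set of $w$ has mean curvature $-Q[w]/|\nabla w|$. Away from $Z$ we have $Q[u]=-1$ and $q=H^{-2}$.

For a symmetric matrix $S$, let $\|S\|$ be its operator norm and let $\tr_kS$ be the sum of its $k$ largest eigenvalues, which is a convex function of $S$. If $\tr_k\nabla^2w\leq-c$, then the regular superlevel sets of $w$ are $k$-convex and $Q[w]\leq-c$.

\subsection{Estimates for the arrival time}

We first express the known structure theory in terms of $u$.

\begin{proposition}[arrival time]\label{prop_arrival}
There are $c$ and $C$, depending only on $n$, such that for every $b\geq1$ there is a neighborhood $U$ of $Z$ with
\begin{equation}\label{eq_arrival}
|\nabla^2u|+\sqrt q\,|\nabla^3u|\leq C,\qquad\nabla^2u\leq\frac1{2b},\qquad\tr_k\nabla^2u\leq-c\qquad\text{on }U\setminus Z.
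\end{equation}
\end{proposition}

\begin{proof}
Let $\mathcal{A}$ be the class of smooth convex ancient flows, defined for $t\leq0$, that satisfy $H(0,0)=1$, have interior tangent balls of radius $1/H$, and have entropy at most that of $\R^{k-1}\times S^{n-k+1}$. By the global convergence theorem of Haslhofer-Kleiner \cite{HK_convex}, this class is compact under locally smooth convergence.

Suppose that $x_j\notin Z$ converges to a point of $Z$, and rescale the level set flow at $(x_j,u(x_j))$ by the mean curvature. By \cite{HK_convex}, a subsequence converges, smoothly near the origin, to a convex ancient noncollapsed flow. Such flows have inscribed radius at least $1/H$ \cite{Brendle,HK_inscribed}. The tangent flows at points of $Z$ are cylinders with at most $k-1$ flat directions \cite[Theorem 1.17]{CHN}, so by the monotonicity formula the limit lies in $\mathcal{A}$.

The arrival time $\bar u$ of a convex ancient flow is concave \cite[Proposition 3.2]{BLL}. The estimates \eqref{eq_arrival} are scale invariant. By compactness it thus suffices to show that $\dim\ker\nabla^2\bar u(0)\leq k-1$ for every flow in $\mathcal{A}$.

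Write the flow as the product of $\R^m$ and a strictly convex flow. On the second factor, the tangential part of $\nabla^2\bar u$ is $-A/H$, and its Schur complement is $-Y/H^3$, where
\[
Y=\partial_tH-A^{-1}(\nabla H,\nabla H)\geq0.
\]
So the kernel has dimension $m$ where $Y>0$, and $m+1$ where $Y=0$. By Hamilton's computation \cite{Ham}, $Y$ is a supersolution of the linearized flow. Hence, by the strong maximum principle, $Y(0,0)=0$ implies $Y\equiv0$. In either case, the dimension of the kernel is nowhere smaller than at the origin. The blowdown of the flow is a cylinder $\R^i\times S^{n-i}$ \cite{HK_convex}, and $i\leq k-1$ by the entropy bound. For this cylinder the kernel has dimension $i$. Since the convergence to the blowdown is smooth at negative times, the assertion follows.
\end{proof}

We will fix $b=b(n)$ large below, and we shrink $U$ whenever needed. Take a fixed $d>0$ such that \eqref{eq_arrival} holds almost everywhere in the $2d$-neighborhood of $Z$. For $0<a\leq b$ and $x$ close to $Z$, consider the sup-convolution (cf.\ \cite{LL})
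\begin{equation}
u_a(x)=\max_{|y-x|\leq d}\Big(u(y)-\frac{|x-y|^2}{2a}\Big),\qquad u_0=u.
\end{equation}
The function in parentheses has Hessian at most $-1/(2a)$. So if $|\nabla u(x)|<d/(4b)$, the maximum is attained at a unique interior point $y$, determined by $y-x=a\nabla u(y)$. The upper and two-sided Hessian bounds for $u$ give
\begin{equation}\label{eq_gradcomp}
(1+Ca)^{-1}|\nabla u(x)|\leq|\nabla u(y)|\leq2|\nabla u(x)|.
\end{equation}
In particular, $y\notin Z$ if $x\notin Z$. By the implicit function theorem, $u_a(x)$ is smooth on $[0,b]\times(U\setminus Z)$, and with $S=\nabla^2u(y)$ we have
\begin{equation}\label{eq_supconv}
\nabla u_a=\nabla u(y),\qquad\partial_au_a=\tfrac12|\nabla u_a|^2,\qquad\nabla^2u_a=S(1-aS)^{-1}.
\end{equation}
It follows that $-1/a\leq\nabla^2u_a\leq1/b$ and $|\nabla^2u_a|\leq C$.

\begin{lemma}[sup-convolutions]\label{lem_sup}
If $b$ is large enough, then for $0\leq a\leq8n$ we have, on $U\setminus Z$,
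\begin{equation}\label{eq_sup1}
Q[u_a]\geq-1+ca,\qquad\tr_k\nabla^2u_a\leq-c,\qquad\|\nabla^2u_{8n}\|\leq\tfrac1{8n},
\end{equation}
and
\begin{equation}\label{eq_sup2}
q^{-1}\big(|\partial_au_a|+|\partial_a^2u_a|\big)+q^{-1/2}|\nabla\partial_au_a|+|\nabla^2\partial_au_a|\leq C.
\end{equation}
\end{lemma}

\begin{proof}
We have $S(1-aS)^{-1}\geq S+caS^2$. On the hyperplane $\nabla u(y)^\perp$ the trace of $S$ is $-1$, so the trace of $S^2$ is at least $1/n$. This proves the first inequality. The $k$-th largest eigenvalue of $S$, and hence that of $\nabla^2u_a$, is at most $-c$, while all eigenvalues of $\nabla^2u_a$ are at most $1/b$. This proves the second. The third holds once $b\geq8n$. Finally, \eqref{eq_sup2} follows by differentiating \eqref{eq_supconv} and using \eqref{eq_arrival} and \eqref{eq_gradcomp}.
\end{proof}

\subsection{A Lyapunov function}

Let $\top$ denote the part tangent to the level sets of $u$. The linearization of $Q$ at $u$ is
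\begin{equation}
\J z=\tr(\nabla^2z)^\top-2q^{-1}\nabla^2u(\nabla u,\nabla^\top z).
\end{equation}
It satisfies $\J(\Phi(z))=\Phi'(z)\J z+\Phi''(z)|\nabla^\top z|^2$, as well as $\J u=-1$ and $\J(\partial_iu)=0$. Consequently,
\begin{equation}\label{eq_Jq}
\J q=2\sum_i|\nabla^\top\partial_iu|^2\geq\frac2n.
\end{equation}
We would like a negative power of $q$ to be a supersolution, but the term $|\nabla^\top q|^2$ is not small enough for this to follow. The next lemma provides a substitute for $q$.

\begin{lemma}[Lyapunov function]\label{lem_lyapunov}
For a suitable $b=b(n)$ there is a smooth function $s$ on $U\setminus Z$ with $cq\leq s\leq Cq$, $|\nabla s|\leq C\sqrt q$ and $|\nabla^2s|\leq C$, such that
\begin{equation}\label{eq_lyapunov}
\J s\geq\tfrac12,\qquad|\nabla^\top s|^2\leq\tfrac18s.
\end{equation}
\end{lemma}

\begin{proof}
Until $b$ is fixed, all constants are independent of $b$. Let $\sigma=u_b-u$. Testing the maximum with $y=x+c\nabla u(x)$ gives $\sigma\geq cq$. Since the function being maximized has Hessian at most $-1/(2b)$, we also have $\sigma\leq bq$, and $\sigma\geq|x-y|^2/(4b)=\frac b4|\nabla u_b|^2$ for the maximum point $y$. Together with \eqref{eq_gradcomp} and $\|\nabla^2u_b\|\leq1/b$, this yields
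\begin{equation}\label{eq_sigma}
|\nabla^\top\sigma|^2\leq\frac{4\sigma}b,\qquad|\J\sigma-1|\leq\frac Cb+C\min\Big(1,\sqrt{\frac\sigma{bq}}\Big).
\end{equation}
So $\sigma$ has the required properties except where $\sigma/q$ is large, and there we correct it by a multiple of $q$.

Let $\tau=\log(\sigma/q)$. Both $\sigma$ and $q$ have gradient at most $C\sqrt q$ and bounded Hessian, so $|\nabla\tau|^2+|\nabla^2\tau|\leq C/q$. Set
\[
s=\sigma+\Phi(\tau)q,
\]
where $\Phi$ is smooth and nondecreasing, $\Phi=0$ on $(-\infty,\tau_1]$, $\Phi=M$ on $[\tau_2,\infty)$, and $|\Phi'|+|\Phi''|\leq\theta$. By \eqref{eq_Jq}, for $\theta=\theta(n)$ small we have
\[
\J s\geq\J\sigma+\tfrac2n\Phi(\tau)-\tfrac14.
\]
Since $\J\sigma\geq-C$, we can fix $M=M(n)\geq1$ so that $\J s\geq\frac12$ wherever $\Phi(\tau)=M$. Next,
\[
|\nabla^\top s|^2\leq\big(8b^{-1}+CM^2e^{-\tau_1}\big)\sigma.
\]
Fix $\tau_1$ with $CM^2e^{-\tau_1}\leq\frac1{16}$, and then fix $\tau_2$ so large that $\Phi$ exists. Finally, by \eqref{eq_sigma} we can fix $b\geq128$ so large that $\J\sigma\geq\frac34$ on $\{\tau\leq\tau_2\}$ and that Lemma \ref{lem_sup} applies. This proves \eqref{eq_lyapunov}, and the remaining bounds are immediate.
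\end{proof}

\subsection{Construction of the barriers}

Below, $h$ is comparable to the square of the surgery scale, and $o(1)$ denotes a quantity that tends to zero as $h\to0$ with $K_0$ fixed.

\begin{theorem}[barriers]\label{thm_barrier}
There is a neighborhood $U$ of $Z$ such that for all small $h>0$ there are smooth Morse functions $w_t:K_0\to\R$, $t\geq0$, for which the sets $W_t=\{w_t\geq t\}$ are domains, $W_0=K_0$, and:
\begin{enumerate}[(a)]
\item $|w_t-u|\leq Ch$. On $\{q\geq h\}$ we have
\begin{equation}\label{eq_decay}
\sum_{j=0}^2h^{j/2-1}|\nabla^j(w_t-u)|\leq\frac{Ch}q+o(1).
\end{equation}
\item On $U$ we have $|\nabla w_t|\leq C\sqrt{q+h}$, $|\nabla^2w_t|\leq C$ and $\tr_k\nabla^2w_t\leq-c$. On $\{w_t=t\}$ we have $|\nabla w_t|\geq c\sqrt h$.
\item Apart from finitely many inward jumps, $\partial W_t$ moves piecewise smoothly with inward normal velocity at least $H$.
\item For $t'<t$, the domain $W_{t'}$ is diffeomorphic to $W_t$ with finitely many handles of index at most $k-1$ attached.
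\end{enumerate}
\end{theorem}

\begin{proof}
\emph{Step 1: A subsolution with small Hessian near $Z$.} Let $0<\theta\ll\lambda\ll1$ be dimensional constants, and on $U$ put
\[
v=\frac{\lambda h^2}{s+h},\qquad\kappa=\frac{h^2}{(s+h)^2}.
\]
By Lemma \ref{lem_lyapunov} (Lyapunov function),
\begin{equation}\label{eq_Jv}
\J v=\lambda\kappa\Big(-\J s+\frac{2|\nabla^\top s|^2}{s+h}\Big)\leq-\frac{\lambda\kappa}4.
\end{equation}
Let $a(x)\in[0,8n]$ be a smooth function of $\log(q/h)$, whose first two derivatives in that variable are bounded by $\theta$, such that $a=0$ for $q\geq h$ and $a=8n$ for $q\leq\gamma h$. Here $\gamma=\gamma(n,\theta)>0$. Define
\[
\hat w(x)=u_{a(x)}(x)-v(x).
\]
Write $\mathbf{j}(z)=(q^{-1/2}\nabla z,\nabla^2z)$. Then $Q[z]$ is a smooth function of $\mathbf{j}(z)$ where $\nabla z\neq0$, and its differential at $\mathbf{j}(u)$ is $\J$. Fix $x\in U\setminus Z$ and freeze $a=a(x)$. By \eqref{eq_sup2} and the bounds on $s$, at $x$ we have
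\[
|\mathbf{j}(u_a)-\mathbf{j}(u)|\leq Ca,\qquad|\mathbf{j}(v)|\leq C\lambda\kappa,\qquad|\mathbf{j}(\hat w)-\mathbf{j}(u_a)+\mathbf{j}(v)|\leq C\theta\kappa.
\]
For the last estimate we used that $\kappa\geq c$ on $\{q\leq h\}$. By \eqref{eq_gradcomp}, the first component of $\mathbf{j}(u_a)$ has norm between $c$ and $2$. Hence Taylor's theorem, \eqref{eq_sup1} and \eqref{eq_Jv} give
\begin{equation}
Q[\hat w]\geq-1+ca+\tfrac14\lambda\kappa-C(a\lambda+\lambda^2+\theta)\kappa\geq-1,
\end{equation}
if first $\lambda$ and then $\theta$ are chosen small.

Let $\xi$ be a cutoff function, independent of $h$, that is supported in $U$ and equals $1$ near $Z$. On $K_0$ define
\[
w=(1-h^{3/2})\big(u+\xi(\hat w-u)\big),
\]
and replace $U$ by the interior of $\{\xi=1\}$. Outside $U$, the function $\xi(\hat w-u)$ has $C^2$-norm at most $C(K_0)h^2$. So for small $h$ we have
\begin{equation}\label{eq_subsol}
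Q[w]\geq-1\quad\text{and}\quad c\sqrt q\leq|\nabla w|\leq C\sqrt q\qquad\text{on }K_0\setminus Z.
\end{equation}
The function $w$ is positive in the interior of $K_0$, vanishes on $\partial K_0$, and satisfies (a). By Lemma \ref{lem_sup} (sup-convolutions), for $\lambda$ and $\theta$ small we also have
\begin{equation}\label{eq_hess}
|\nabla^2w|\leq C,\quad\tr_k\nabla^2w\leq-c\quad\text{on }U,\qquad\|\nabla^2w\|\leq\tfrac1{6n}\quad\text{on }\{q\leq\gamma h\},
\end{equation}
away from the null set $Z$. Near $Z$, the function $\hat w-u+\lambda h$ is $O(q)$ and its gradient is $O(\sqrt q)$. Thus $w$ extends across $Z$ as a $C^{1,1}$ function.

\emph{Step 2: Passing to a Morse function.} Rescale parabolically so that $h=1$. Let $N=\{q\leq\gamma/4\}$, and let $N_d$ be its $d$-neighborhood. Since $\sqrt q$ is locally $C$-Lipschitz in $U$, there is $d=d(n)$ with $N_{3d}\subset\{q<\gamma\}$. All remaining modifications are supported in $N_{3d}$. They are so small that $|\nabla w|\geq c$ outside $N$ remains true, and so does \eqref{eq_hess} with adjusted constants and with $\frac1{2n}$ in place of $\frac1{6n}$.

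First replace $w$ by $w+\chi(\zeta_\eps*w-w)$, where $\chi$ equals $1$ on $N_{2d}$, is supported in $N_{3d}$, and has bounded derivatives. The gradient changes by $O(\eps)$, and the new Hessian is
\[
(1-\chi)\nabla^2w+\chi\,\zeta_\eps*\nabla^2w+O(\eps).
\]
The conditions in \eqref{eq_hess} are convex, so this is admissible for a small $\eps=\eps(n)$. Now $w$ is smooth, and $|\nabla^jw|\leq C$ on $N_{2d}$ for $1\leq j\leq3$.

Next we use a simple form of Donaldson's quantitative transversality argument \cite{Don}. Cover $N$ by finitely many closed balls $B_i$ of radius $d/2$ with centers $z_i\in N$, such that the balls $2B_i$ fall into at most $C$ families of pairwise disjoint balls. For every $\delta>0$ there is $\eta=\eta(n,\delta)>0$ with the following property: if $|\nabla^jf|\leq C$ on $B_i$ for $1\leq j\leq3$, then some vector $e$ with $|e|\leq\delta$ satisfies
\[
|\nabla f-e|+|\det\nabla^2f|\geq\eta\qquad\text{on }B_i.
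\]
Indeed, the gradients of a sequence of counterexamples would subconverge in $C^1$, and by Sard's theorem the limit has a regular value $e$ with $|e|\leq\delta$. We treat the families one after another. For each ball $B_i$ in the current family we subtract from $w$ the function $\langle e,x-z_i\rangle$, cut off in $2B_i\setminus B_i$. At each stage we choose $\delta$ so small that the lower bounds obtained earlier are at most halved. Since the number of stages is bounded, we end with
\[
|\nabla w|+|\det\nabla^2w|\geq c\qquad\text{on }N.
\]
By the inverse function theorem and the bound on $\nabla^3w$, the critical points $p_i\in N$ of $w$ are nondegenerate and have mutual distance at least $4d'$, where $0<d'=d'(n)\leq d$. Moreover,
\begin{equation}\label{eq_morse}
|\nabla w|\geq c\min\big(1,\dist(\cdot,\{p_i\})\big).
\end{equation}

\emph{Step 3: Skipping the critical values.} Let $\psi_i$ be translates of a fixed cutoff function, equal to $1$ on $B(p_i,d')$ and supported in $B(p_i,2d')$. For a small $\vartheta=\vartheta(n)>0$, let $F(t)=0$ for $t<-\vartheta$ and $F(t)=\frac12\max(3\vartheta-t,0)$ for $t\geq-\vartheta$. Then $|t+F(t)|\geq\vartheta$ for all $t$. Define
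\begin{equation}
w_t=w-\sum_iF(t-w(p_i))\psi_i.
\end{equation}
This changes $w$ by $O(\vartheta)$ in $C^2$, and by a constant on each $B(p_i,d')$. So $w_t$ has the same critical points as $w$ and still satisfies \eqref{eq_morse}. In the rescaled units $w(p_i)$ is large, so $w_0=w$ and $W_0=K_0$. On $\{w_t=t\}\cap B(p_i,d')$ we have $|w-w(p_i)|\geq\vartheta$, and thus $|x-p_i|\geq c\sqrt\vartheta$. By \eqref{eq_morse} this gives $|\nabla w_t|\geq c$ on $\{w_t=t\}$. This proves (a) and (b).

The jumps of $w_t$ are downward. Between them, the velocity condition in (c) reads $1-\partial_tw_t\geq-Q[w_t]$. Outside $N_{3d}$ this is \eqref{eq_subsol}. In $N_{3d}$ it holds because $\partial_tw_t\leq\frac12$ and $|Q[w_t]|\leq n\|\nabla^2w_t\|\leq\frac12$.

For (d), fill in each jump by linear interpolation. Then $w_t-t$ becomes a continuous monotone family of functions with fixed critical points $p_i$, and near $p_i$ these functions differ from $w$ by constants. Each critical value crosses zero once. By Morse theory, when such a crossing is traversed backwards in time, the superlevel set gains a handle whose index is the number of positive eigenvalues of $\nabla^2w(p_i)$. This number is at most $k-1$, since $\tr_k\nabla^2w(p_i)<0$.
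\end{proof}

\bigskip

\section{Surgery along the barriers}

We now show that a flow trapped between $W_t$ and $L_t$ admits a surgery that keeps it trapped.

\begin{theorem}[surgery for $k$-convex domains]\label{thm_reset}
There are $\eps=\eps(n)>0$, $\Gamma=\Gamma(n)$ and $\alpha=\alpha(K_0)>0$ such that the following holds for all small $h$, with $r=\eps\sqrt h$. Let $\{K_\tau\}_{\tau\in[t',t]}$ be a smooth $k$-convex mean curvature flow with $\rho(K_{t'})\geq2r$ and $W_{t'}\subseteq K_{t'}\subseteq L_{t'}$, where $t$ is the first time at which $\rho=r$. Assume that $t$ is at least half the first singular time of $K_0$. Then
\begin{equation}\label{eq_sandwich}
W_\tau\subseteq K_\tau\subseteq L_\tau\qquad\text{for }\tau\in[t',t].
\end{equation}
Moreover, $K^-=K_t$ admits a $(\Gamma,r)$-surgery such that $W_t\subseteq K^+\subseteq K^-$, and $K^+$ is $k$-convex, is isotopic to $W_t$, and satisfies $H\rho_{K^+}\geq\alpha$.
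\end{theorem}

\begin{proof}
The inclusions \eqref{eq_sandwich} follow from the comparison principle and Theorem \ref{thm_barrier}(c). We will choose $\eps\leq1$ first, then a large $R=R(n,\eps)$, and finally $h$. The constants $c$ and $C$ do not depend on these choices.

For small $h$, the right side of \eqref{eq_decay} is at most $\omega:=C/R$ on $\{q\geq Rh\}$. On this set we also have
\begin{equation}\label{eq_flat}
r|\nabla^2u|+r^2|\nabla^3u|\leq CR^{-1/2}\sqrt q.
\end{equation}
In $U$ this follows from \eqref{eq_arrival}, and outside $U$ it holds since $h$ is small. Let $V=\{q>2Rh\}$.

\begin{claim}[defining function]\label{claim_def}
There is a smooth function $f$ on $V$ such that $K^-\cap V=\{u+f\geq t\}$ and $|\nabla^jf|\leq C\omega hr^{-j}$ for $j\leq2$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim_def}]
Both properties survive patching by a partition of unity at scale $r$. So it suffices to find $f$ on each ball centered in $V$ whose radius is a small dimensional multiple of $r$. By \eqref{eq_sandwich}, near such a ball we have
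\begin{equation}\label{eq_layer}
\{u\geq\tau+\omega h\}\subseteq K_\tau\subseteq\{u\geq\tau\}.
\end{equation}
If the ball misses $\{t\leq u\leq t+\omega h\}$, take $f=0$. By our assumption on $t$, this covers all balls near $\partial K_0$.

Otherwise choose coordinates $(x',x_{n+1})$ in which $\nabla u$ points upward at the center. Work in a larger concentric ball, of radius $cr$, for times $\tau\in[t-cr^2,t]$. By \eqref{eq_flat}, $\nabla u$ is almost constant there. Hence $\partial L_\tau$ is the graph of a function $\varphi_0(\cdot,\tau)$ of small slope, which moves by at most $Cr^2/\sqrt q\ll r$. By \eqref{eq_layer}, $\partial K_\tau$ lies in a layer of width $C\omega h/\sqrt q\ll r$ above this graph and separates the two sides of the layer. Since $\rho(K_\tau)\geq r$, it is the graph of a single function $\varphi(\cdot,\tau)$ of small slope.

By Proposition \ref{prop_basic}(a) we have $t-t'\geq2cr^2$. So both functions solve graphical mean curvature flow on this time interval, with derivative bounds at scale $r$. Their difference solves a linear uniformly parabolic equation, and the interior Schauder estimates give
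\[
|\nabla^j(\varphi-\varphi_0)(\cdot,t)|\leq C\omega hq^{-1/2}r^{-j}\qquad(j\leq2).
\]
With both functions evaluated at time $t$, set
\[
f(x)=t-u(x',\varphi)=-(\varphi-\varphi_0)\int_0^1\partial_{n+1}u\big(x',\varphi_0+\lambda(\varphi-\varphi_0)\big)\,d\lambda.
\]
Since $u$ is increasing in $x_{n+1}$, the set $\{u+f\geq t\}$ coincides with $K^-$ in the ball. The bounds on $f$ follow from \eqref{eq_flat}.
\end{proof}

Let $\chi\in[0,1]$ be a fixed smooth function of $q/(Rh)$ that equals $1$ for $q\leq3Rh$ and $0$ for $q\geq4Rh$. Define
\begin{equation}
g=\chi w_t+(1-\chi)(u+f),\qquad K^+=\{g\geq t\}.
\end{equation}
Since $W_t\subseteq K^-$, we have $W_t\subseteq K^+\subseteq K^-$. The removed set $D=K^-\setminus K^+$ lies in $\{q\leq4Rh\}\subset U$. Outside $V$ we have $g=w_t$, while on $V$
\begin{equation}\label{eq_gclose}
h^{-1/2}|\nabla(g-u)|+|\nabla^2(g-u)|\leq C\eps^{-2}R^{-1}.
\end{equation}
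For $R$ large, \eqref{eq_arrival} and \eqref{eq_gclose} show that $g$ has no critical points in $V$, and that $g$ satisfies Theorem \ref{thm_barrier}(b) with constants independent of $\eps$ and $R$. The same holds for all convex combinations of $g$ and $w_t$. Hence $K^+$ is a domain isotopic to $W_t$. It is $k$-convex in $U$ since $\tr_k\nabla^2g<0$, and elsewhere since it agrees with $K^-$.

Applying Taylor's theorem to $g$ in \eqref{eq_rho}, we find at boundary points in a fixed smaller neighborhood of $Z$ that
\[
\rho_{K^+}\geq c|\nabla g|\geq c\sqrt h,\qquad H\geq c/|\nabla g|.
\]
Outside that neighborhood, \eqref{eq_gclose} bounds $\rho_{K^+}$ and $H$ from below by a positive constant depending only on $K_0$. This gives $H\rho_{K^+}\geq\alpha$, and it gives $\rho(K^+)\geq2r$ for a suitable $\eps=\eps(n)$.

Next we check Definition \ref{def_surgery}(b). Let $z\in D$. Then $q(z)\leq4Rh$, and $u(z)\leq t+Ch$ because $z\notin W_t$. Thus $u\leq t+C\sqrt R\,h$ on $\bar B(z,\sqrt h)$. Suppose that $z\in\bar B(y,\ell)\subseteq K^-$ with $\ell\geq\sqrt h$. Since $K^-\subseteq L_t$, comparison with a shrinking ball gives $u(x)\geq t+(\ell^2-|x-y|^2)/(2n)$ on $\bar B(y,\ell)$. Choosing $x\in\bar B(z,\sqrt h)$ with $|x-y|\leq\ell-\sqrt h$, we get $\ell\leq C\sqrt{Rh}$. So for $\Gamma=\Gamma(n)$ large, $z$ lies in no closed ball of radius $\Gamma r$ contained in $K^-$. A nearest point $x\in\partial K^-$ therefore satisfies $|z-x|<\Gamma r$ and $\rho_{K^-}(x)<\Gamma r$.

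Finally, consider the unit vector field $X=-\nabla g/|\nabla g|$. It equals $\nu$ on $\partial K^+$, and on $D$ we have $\dive X=-Q[g]/|\nabla g|\geq c/\sqrt{Rh}$. The finitely many critical points of $g$ do not contribute to the divergence theorem. Thus, for $\phi>0$,
\[
\mu_{K^-}(\phi)-\mu_{K^+}(\phi)\geq\int_D\dive(\phi X)\geq\int_D\Big(\frac{c\,\phi}{\sqrt{Rh}}-|\nabla\phi|\Big).
\]
This implies \eqref{eq_weighted} once $\Gamma r\geq2\sqrt{Rh}/c$, and completes the proof.
\end{proof}

\bigskip

\section{Existence, convergence and nonexistence}

\begin{proof}[Proof of Theorem \ref{thm_general}]
Run the smooth flow until $\rho=r$. By Proposition \ref{prop_basic}(a), Theorem \ref{thm_surgery} (surgery for arbitrary domains) applies with a dimensional constant $C_1$. The new domain has $\rho\geq2r$, so we can repeat this as long as it is nonempty. The area decreases along the smooth flows, and by Proposition \ref{prop_basic}(b) it drops by at least $cr^n$ at each surgery. Hence we reach the empty set after at most $Cr^{-n}\Hn(\partial K_0)$ surgeries.
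\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_convex}]
Set $h=(r/\eps)^2$ and argue in the same way, now with Theorem \ref{thm_reset} (surgery for $k$-convex domains). For small $r$ its hypotheses hold at the first surgery time, because $W_0=K_0=L_0$. They hold at later surgery times by induction, since the smooth flow preserves $k$-convexity. This gives a $(\Gamma,r)$-flow satisfying (a).

After decreasing $\alpha$, the inequality $H\rho_K\geq\alpha$ holds initially and after every surgery. It is preserved in between by Andrews' theorem \cite{Andrews}, which proves (b). If $t$ is a surgery time and $t'$ is the preceding one, or zero, then $K_t^-$ is isotopic to $W_{t'}$ and $K_t^+$ is isotopic to $W_t$. So (c) follows from Theorem \ref{thm_barrier}(d). Finally, (d) follows from $W_t\subseteq K_t\subseteq L_t$ and $|w_t-u|\leq Ch$.
\end{proof}

The next theorem holds in every dimension and uses only the definitions.

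\begin{theorem}[convergence]\label{thm_convergence}
Let $\{K^j_t\}$ be $(\Gamma,r_j)$-flows starting at $K_0$, where $r_j\to0$. Along a subsequence, for every $t\geq0$ we have $\mu_{K^j_t}\to\mu_t$ weakly and $K^j_t\to E_t$ in $L^1_{\mathrm{loc}}$. Here $\{\mu_t\}$ is an integral Brakke flow starting at $\mu_{K_0}$, and
\begin{equation}
\mu_{E_t}\leq\mu_t,\qquad|E_t\sd E_{t'}|\leq\Hn(\partial K_0)\,|t-t'|^{1/2}.
\end{equation}
\end{theorem}

\begin{proof}
Let $A_0=\Hn(\partial K_0)$. Along each flow, the area, the integral $\iint H^2$ and the total area lost in surgeries are at most $A_0$. Given a nonnegative $\phi\in C^2_c(\R^{n+1})$ with $\phi\not\equiv0$, apply \eqref{eq_weighted} to $\phi+\Gamma r_j\sup|\nabla\phi|$. This shows that at a surgery the integral of $\phi$ increases by at most $\Gamma r_j\sup|\nabla\phi|$ times the area lost. Hence, for $t'<t$,
\begin{equation}\label{eq_brakke}
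\mu_{K^j_t}(\phi)-\mu_{K^j_{t'}}(\phi)\leq\int_{t'}^t\!\!\int\big(-\phi H^2+\langle\nabla\phi,\vec H\rangle\big)\,d\mu_{K^j_\tau}\,d\tau+\Gamma r_jA_0\sup|\nabla\phi|.
\end{equation}
The same holds for time-dependent $\phi$, with the additional term $\partial_\tau\phi$.

We now argue as in Ilmanen's compactness theorem \cite[Section 7]{Ilmanen}. The inner integral in \eqref{eq_brakke} is at most $C(\phi)A_0$. So $\mu_{K^j_t}(\phi)-C(\phi)A_0t$ is nonincreasing up to an error that tends to zero. Helly's theorem and a diagonal argument give a limit $\mu_t$ for every $t$. For almost every $\tau$, Allard's compactness theorem shows that $\mu_\tau$ is integral, and that the upper limit of the inner integrals is at most the corresponding integral for $\mu_\tau$. Brakke's inequality then follows from Fatou's lemma.

By the Cauchy-Schwarz inequality and \eqref{eq_weighted} with $\phi=1$, we have $|K^j_t\sd K^j_{t'}|\leq A_0(|t-t'|^{1/2}+\Gamma r_j)$. Compactness and lower semicontinuity for sets of finite perimeter give the remaining assertions.
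\end{proof}

For the nonexistence theorem we use the flows constructed by Liu \cite[Theorem 1.4 and Sections 2--4]{Liu}, following Vel\'azquez \cite{Vel}. For each $n\geq7$ there is a smooth mean curvature flow of domains $\{K_t\}_{t\in[0,T)}$ in $\R^{n+1}$ that becomes singular at time $T$ only at the origin, and there is a scale $\lambda(t)$ tending to zero as $t\to T$, such that:
\begin{enumerate}[(i)]
\item $\lambda(t)^{-1}\partial K_t$ converges locally smoothly to a smooth leaf of the Hardt-Simon foliation \cite{HaSi} of an area-minimizing quadratic cone. The leaf is nonflat and bounds a perimeter minimizer.
\item In a fixed neighborhood of the origin, outside a ball whose radius is a fixed multiple of $\lambda(t)$, the hypersurface $\partial K_t$ is a graph over the cone with small scale invariant $C^2$-norm.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm_non}]
Take $K_0$ as above, and suppose that there are $(\Gamma,r_j)$-flows starting at $K_0$ with $r_j\to0$. Their first surgery times $t_j$ tend to $T$. In this proof constants may depend on $K_0$. By (ii) and smoothness away from the origin, $\rho_{K_t}(x)\geq c|x|$ for $|x|\geq C\lambda(t)$. Together with (i), this shows that $\rho(K_t)$ is comparable to $\lambda(t)$ and is attained in $B(0,C\lambda(t))$.

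So along a subsequence, $r_j^{-1}K^-_{t_j}$ converges locally smoothly to a perimeter minimizer $K$ with $\rho_K(x)=1$ at some point $x$. We may also assume that $r_j^{-1}K^+_{t_j}$ converges in $C^1_{\mathrm{loc}}$ to a set $K'$ that has tangent balls of radius $2$ on both sides at each boundary point. In particular, $|K\sd K'|>0$.

Let $\phi(x)=\exp\big(-\sqrt{1+|x|^2}/(2\Gamma)\big)$. All rescaled domains have $\rho\geq1$, and hence uniformly bounded area in unit balls. Thus \eqref{eq_weighted} passes to the limit and gives
\begin{equation}\label{eq_limitweight}
\mu_{K'}(\phi)+\frac1\Gamma\int_{K\sd K'}\phi\leq\mu_K(\phi)<\infty.
\end{equation}
On the other hand, $K$ minimizes perimeter. So for almost every ball $B$ centered at the origin we have $\mu_K(B)\leq\mu_{K'}(B)+\Hn((K\sd K')\cap\partial B)$. Integrating over the superlevel sets of $\phi$, we obtain
\[
\mu_K(\phi)\leq\mu_{K'}(\phi)+\int_{K\sd K'}|\nabla\phi|\leq\mu_{K'}(\phi)+\frac1{2\Gamma}\int_{K\sd K'}\phi.
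\]
Since $|K\sd K'|>0$, this contradicts \eqref{eq_limitweight}.
\end{proof}

\bigskip

\end{document}
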